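\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\zfc{{\mathsf{ZFC}}}
\newcommand\coll{\mathrm{Coll}}
\newcommand\res{{\upharpoonright}}
\newcommand{\PI}{\boldsymbol\Pi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}
\title{Unravelling Projective Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A covering of an infinite game is a second game, with richer moves, whose strategies can be translated back to the first. It unravels a set of plays if it turns that set into a clopen one. Martin unravelled the Borel sets, and Neeman unravelled the coanalytic sets from a large cardinal hypothesis.

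We prove that if there is a supercompact cardinal $\kappa$, then every projective set, and indeed every set of reals in $L(\mathbb{R})$, can be unravelled. More precisely, a set of reals is ${<}\kappa$-universally Baire exactly when all of its continuous preimages in game trees of size less than $\kappa$ can be unravelled.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $A$ be a subset of the Baire space $\N^\N$. Suppose two players take turns choosing the terms of a sequence $x$, and Player I wins just in case $x\in A$. There is a cheap way of making this game short: let Player I open by naming an entire strategy, and let Player II reply with any play consistent with it. After these two moves the winner is known, however complicated $A$ may be.

Unfortunately, the short game says little about the original one. A strategy for Player II in the short game selects one play against each strategy for Player I, and all of these plays could be selected from a Bernstein set. No strategy in the original game has all of its plays in such a set.

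Coverings, introduced by Martin \cite{Ma85}, shorten a game without losing track of its strategies. A \emph{game tree} is a nonempty set $T$ of finite sequences, called positions, which is closed under initial segments and has no maximal elements. Its infinite branches, or plays, form a topological space $[T]$. We regard strategies as subtrees of $T$, and write $\sigma\res n$ for the set of positions in $\sigma$ of length at most $n$. A \emph{covering} of $T$ is a triple $(\tilde T,\pi,\varphi)$ with the following properties.
\begin{enumerate}
\item[(C1)] $\tilde T$ is a game tree, and $\pi:\tilde T\to T$ preserves length and extension. Thus $\pi$ also maps $[\tilde T]$ to $[T]$.
\item[(C2)] $\varphi$ maps each strategy $\tilde\sigma$ in $\tilde T$ to a strategy for the same player in $T$, and $\varphi(\tilde\sigma)\res n$ depends only on $\tilde\sigma\res n$.
\item[(C3)] For every $x\in[\varphi(\tilde\sigma)]$ there is $\tilde x\in[\tilde\sigma]$ with $\pi(\tilde x)=x$.
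\end{enumerate}
It is a \emph{$k$-covering} if $\tilde T\res 2k=T\res 2k$ and $\pi$ is the identity on these positions. It \emph{unravels} a set $A\subset[T]$ if $\pi^{-1}[A]$ is clopen in $[\tilde T]$. In that case one of the players wins the game on $\pi^{-1}[A]$, and $\varphi$ converts a winning strategy into one for the game on $A$. So sets that can be unravelled are determined.

\begin{center}
---\,---
\end{center}

Martin's inductive proof of Borel determinacy establishes the following stronger statement.

\begin{theorem}[Martin \cite{Ma85}]
For every game tree $T$, every Borel subset of $[T]$ can be unravelled.
\end{theorem}

The covering trees grow with the Borel rank, as they must by work of Friedman \cite{Fr71}. To go beyond the Borel sets of reals one needs large cardinals, and the first step was taken by Neeman.

\begin{theorem}[Neeman \cite{Ne00,Ne06}]
Suppose there is a cardinal $\kappa$ such that every subset of $V_{\kappa+1}$ belongs to the ultrapower of $V$ by some measure on $\kappa$. Then every $\PI^1_1$ set of reals can be unravelled.
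\end{theorem}

Determinacy itself is known to extend much further. Martin and Steel \cite{MS89} proved it for the projective sets, and Woodin \cite{Wo88} extended it to all sets of reals in $L(\mathbb{R})$. The auxiliary games behind these results are not coverings, however: they are tailored to one payoff set, and a strategy for the second player is translated correctly only along plays in that set. To the best of our knowledge, it has remained open whether any large cardinal hypothesis implies that every $\PI^1_2$ set can be unravelled.

We show that a supercompact cardinal suffices, and we identify the sets for which unravelling is possible in a robust sense.

\begin{theorem}\label{main}
Let $\kappa$ be supercompact and let $A\subset\N^\N$. The following are equivalent:
\begin{enumerate}
\item $A$ is ${<}\kappa$-universally Baire;
\item for every game tree $T\in V_\kappa$ and every continuous $F:[T]\to\N^\N$, the set $F^{-1}[A]$ can be unravelled.
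\end{enumerate}
\end{theorem}

\begin{corollary}\label{maincor}
If there is a supercompact cardinal, then every set of reals in $L(\mathbb{R})$ can be unravelled. In particular, every projective set can be unravelled.
\end{corollary}

Most of the work goes into the next theorem, which applies to games with moves in an arbitrary set and to countably many payoffs at once.

\begin{theorem}\label{covering}
Let $\kappa$ be supercompact, let $T\in V_\kappa$ be a game tree, and let $A_0,A_1,\hdots$ be ${<}\kappa$-universally Baire subsets of $[T]$. Then for every $k$ there is a $k$-covering of $T$, with $\tilde T\subset V_\kappa$, which unravels every $A_m$.
\end{theorem}

Our starting point is the shortening argument in Aguilera's analysis of Borel games of length $\omega^2$ \cite[Section 3]{Ag19}, which goes back to Blass \cite{Bl75}. There the players exchange strategies instead of numbers. A strategy for Player II in the resulting game is carried back in two steps: one shows that the set of outcomes it can produce meets every strategy for Player I, and that this set is determined. The second step is possible in \cite{Ag19} because the strategy can be chosen inside a model of determinacy. A covering has no such freedom, since it has to translate every strategy.

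We recover the second step by letting Player I name a strategy which lives in a \emph{generic extension}. Player II must then answer with a name for a play, and the two players build the generic filter together. After a collapse, the set of outcomes of any strategy for Player II becomes determined. A strategy for Player I avoiding that set would be generic, and so, after an elementary embedding is applied, it would itself be a legal opening move. This leads to a contradiction.

Several ingredients come from elsewhere. Games whose moves describe a generic real are central to Neeman's determinacy proofs \cite{Ne04}. Lemma \ref{LemmaWH} adapts Woodin's method of applying an embedding to the measures on $\kappa$ after collapsing $2^{2^\kappa}$ (see \cite[Section 4]{St09}). The proof of Lemma \ref{LemmaPullback} is a stationary tower argument of a familiar kind (see \cite{La04}).

We do not expect our hypothesis to be optimal, and we leave two questions.

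\begin{question}
Does a proper class of Woodin cardinals imply that every universally Baire set of reals can be unravelled?
\end{question}

\begin{question}
What is the consistency strength of the statement that every $\PI^1_2$ set can be unravelled?
\end{question}

\begin{center}
---\,---
\end{center}

Section \ref{SectPrelim} fixes notation and lists the results we quote. The covering is constructed in Section \ref{SectCovering}, where Theorem \ref{covering} is proved. That proof relies on a way of turning generic strategies into actual ones (Lemma \ref{LemmaPullback}), which is established in Section \ref{SectPullback}. In Section \ref{SectUB} we deduce Theorem \ref{main} and Corollary \ref{maincor}.

\section{Preliminaries}\label{SectPrelim}
We work in $\zfc$. Background on games can be found in Kechris \cite{Ke95}, on large cardinals in Kanamori \cite{Ka03}, and on homogeneous trees and the stationary tower in Larson \cite{La04}.

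\emph{Turn $n$} of a game is the move made at a position of length $n$. The even turns belong to Player I and the odd ones to Player II. A strategy for a player is a subtree which contains exactly one immediate extension of each of its positions at which that player moves, and all immediate extensions of its other positions.

A \emph{tree over} a game tree $R$ is a set $U$ of pairs $(s,t)$, closed under simultaneous restriction, in which $s\in R$ and $t$ is a sequence of the same length as $s$. We write $U_s=\{t:(s,t)\in U\}$ and
\[p[U]=\big\{z\in[R]:\exists w\,\forall n\ \ w\res n\in U_{z\res n}\big\}.\]
In a generic extension, $[R]$ and $p[U]$ are reinterpreted. The statements $z\in p[U]$ and $[\sigma]\cap p[U]=\varnothing$ each concern the existence of a branch through a tree, so they are absolute between transitive models of $\zfc$.

Posets have a greatest element. We use the standard fact that a generic extension by a poset of size at most $\gamma$ is contained in a generic extension by $\coll(\omega,\gamma)$.

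\begin{definition}
Let $\kappa$ be inaccessible and let $T\in V_\kappa$ be a game tree. A set $A\subset[T]$ is \emph{${<}\kappa$-universally Baire} if for every infinite $\gamma<\kappa$ there are trees $S_0$ and $S_1$ over $T$ such that $p[S_1]=A$, $p[S_0]=[T]\setminus A$, and $\coll(\omega,\gamma)$ forces $p[S_0]\cup p[S_1]=[T]$.
\end{definition}

By taking disjoint unions over $\gamma$, one obtains a single pair $S_0,S_1$ which projects to the complement of $A$ and to $A$, and such that every poset in $V_\kappa$ forces $p[S_0]\cup p[S_1]=[T]$.

Let $R$ be a countable game tree and $U$ a tree over $R$ whose second coordinates are sequences from a set $X$. A \emph{tower} is a sequence of ultrafilters $\mu_n$ on $X^n$, possibly principal, in which each $\mu_{n+1}$ projects to $\mu_n$. It is \emph{countably complete} if whenever $B_n\in\mu_n$ for all $n$, there is $w$ with $w\res n\in B_n$ for all $n$. The tree $U$ is \emph{$\gamma$-weakly homogeneous} if there is a countable set of $\gamma$-complete ultrafilters such that, for every $z\in p[U]$, some countably complete tower $(\mu_n)$ from this set satisfies $U_{z\res n}\in\mu_n$ for all $n$.

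We quote the following results.

\begin{theorem}\label{TheoremWH}
Let $U$ be a $\gamma$-weakly homogeneous tree over a countable game tree $R$.
\begin{enumerate}
\item \emph{(Martin--Solovay \cite{MS69}; see \cite[Section 1.3]{La04})} There is a tree $U'$ over $R$ such that $p[U']=[R]\setminus p[U]$ holds in $V$ and in every generic extension by a poset of size less than $\gamma$.
\item \emph{(Martin--Steel \cite{MS89})} If there is a Woodin cardinal below $\gamma$, then the game on $R$ in which Player II wins the plays in $p[U]$ is determined.
\end{enumerate}
\end{theorem}

These are usually stated for $R=\N^{<\N}$. The general case follows by letting natural numbers enumerate the legal moves at each position of $R$.

\begin{theorem}[Woodin; see {\cite[Section 2.7]{La04}}]\label{TheoremTower}
Let $\delta$ be a Woodin cardinal, $\alpha<\delta$ an infinite ordinal, and $a$ a stationary set of countable subsets of $V_\alpha$. Then there is a poset of size $\delta$ in whose generic extensions there is an elementary embedding $i:V\to N$, with $N$ transitive, such that $i[V_\alpha]\in i(a)$.
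\end{theorem}

The poset is the countable stationary tower below the condition $a$. We also use that a supercompact cardinal is a limit of Woodin cardinals \cite[Section 26]{Ka03}. Finally, forcing of size less than $\gamma$ preserves Woodin cardinals above $\gamma$, and every $\gamma$-complete ultrafilter generates a $\gamma$-complete ultrafilter in such an extension.

\begin{proposition}\label{PropPreimage}
Suppose that $A\subset\N^\N$ is ${<}\kappa$-universally Baire, that $T\in V_\kappa$ is a game tree, and that $F:[T]\to\N^\N$ is continuous. Then $F^{-1}[A]$ is ${<}\kappa$-universally Baire.
\end{proposition}
\begin{proof}
For $s\in T$, let $F_0(s)$ be the longest sequence of length at most $|s|$ which is an initial segment of $F(x)$ for all plays $x$ extending $s$. By continuity, the tree $\{s:|F_0(s)|<n\}$ has no infinite branch for any $n$. This remains true in generic extensions, so there too $F_0$ defines a function on all of $[T]$, which we still call $F$.

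Given a tree $S$ over $\N^{<\N}$, let $S^F$ consist of the pairs $(s,t)$ such that $t$ codes, term by term, a pair $(u,w)\in S$ with $|u|=|s|$ and $F_0(s)\subset u$. Then $p[S^F]=F^{-1}[p[S]]$ in $V$ and in every generic extension. Apply this to the trees witnessing that $A$ is ${<}\kappa$-universally Baire.
\end{proof}

\section{Coverings and generic strategies}\label{SectCovering}
The next lemma lets us look for strategies in generic extensions.

\begin{lemma}\label{LemmaPullback}
Let $\delta$ be a Woodin cardinal, $R\in V_\delta$ a game tree, $U$ a tree over $R$, and $J$ one of the players. Suppose that $\PP\in V_\delta$ is a poset and $\dot\tau$ is a $\PP$-name for a strategy for $J$ in $R$ such that
\[\PP\times\coll(\omega,\delta)\text{ forces }[\dot\tau]\subset p[U].\]
Then $J$ has a strategy $\tau$ in $R$ with $[\tau]\subset p[U]$.
\end{lemma}

We postpone its proof to Section \ref{SectPullback} and turn to Theorem \ref{covering}, beginning with the case $k=0$. Fix $\kappa$, $T$, and the sets $A_m$ as in the theorem. For each $m$, fix trees $S^m_0$ and $S^m_1$ over $T$ which project to $[T]\setminus A_m$ and $A_m$, and whose projections cover $[T]$ in every generic extension by a poset in $V_\kappa$.

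For each poset $\mathbb{B}\in V_\kappa$ and each $\mathbb{B}$-name $\dot x\in V_\kappa$ for an element of $[T]$, choose names $\dot c,\dot w_0,\dot w_1,\hdots$ such that $\mathbb{B}$ forces
\[\dot c\in 2^\N\text{ and, for every $m$, $\dot w_m$ witnesses that }\dot x\in p\big[S^m_{\dot c(m)}\big].\]
Call a condition \emph{$n$-decisive} for $\dot x$ if it decides $\dot x\res n$, $\dot c\res n$, and $\dot w_m\res n$ for all $m<n$. The $n$-decisive conditions form a dense open set.

\begin{definition}
Let $\tilde T$ be the tree of positions in the following game.
\begin{align*}
\begin{array}{c|cccccc}
I & (\PP,\dot\sigma,y) & & r_2 & & r_4 &\hdots\\
II & & (\QQ,\dot x,r_1) & & r_3 & &\hdots
\end{array}
\end{align*}
All moves belong to $V_\kappa$, and they are subject to these conditions:
\begin{enumerate}
\item $\PP$ is a poset, and $\dot\sigma$ is a $\PP$-name which is forced to be a strategy for Player I in $T$ with first move $y$. We call $(\PP,\dot\sigma,y)$ an \emph{offer}.
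\item $\QQ$ is a poset, and $\dot x$ is a $(\PP\times\QQ)$-name which is forced to belong to $[\dot\sigma]$.
\item $r_1\geq r_2\geq\hdots$ are conditions in $\PP\times\QQ$, and $r_n$ is $(n+1)$-decisive for $\dot x$.
\end{enumerate}
The map $\pi$ sends the empty position to itself, the position consisting of the offer alone to $\langle y\rangle$, and a position ending with $r_n$ to the value which $r_n$ forces for $\dot x\res(n+1)$.
\end{definition}

\begin{lemma}\label{LemmaClopen}
The pair $(\tilde T,\pi)$ satisfies \emph{(C1)}, and $\pi^{-1}[A_m]$ is clopen for every $m$.
\end{lemma}
\begin{proof}
Offers exist, since $\PP$ may be trivial. Every offer has an answer: take $\QQ$ trivial, and note that a play is determined by a subset of $T$ and so has a name in $V_\kappa$. Since decisive conditions are dense, $\tilde T$ has no maximal positions. It is clear that $\pi$ preserves length and extension.

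Along an infinite play $\tilde x$, the conditions $r_n$ decide longer and longer initial segments of $\dot x$, $\dot c$, and each $\dot w_m$. Let $x=\pi(\tilde x)$, $c$, and $w_m$ be the resulting sequences. For every $n$ we have $(x\res n,w_m\res n)\in S^m_{c(m)}$, because some condition forces this. Hence $x\in A_m$ if and only if $c(m)=1$. The value $c(m)$ is decided by $r_{m+1}$, so it depends only on $\tilde x\res(m+2)$.
\end{proof}

It remains to define $\varphi$. Condition (C2) says that a strategy must be translated while it is being revealed, one level at a time. We express this task as a game.

A \emph{rule for turn $n$} is a function which assigns a legal move to every position of $\tilde T$ of length $n$. There are at most $2^\kappa$ rules.

\begin{definition}
The \emph{translation games} are the following.
\begin{enumerate}
\item The game $R_{II}$ is played like $T$, except that at each turn $n$ belonging to Player I, that player also names a rule $h_{n+1}$ for turn $n+1$. Its \emph{translator} is Player II.
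\item For each offer $o$, the game $R_o$ is played like $T$, except that at each turn $n$ belonging to Player II, that player also names a rule $h_{n+1}$ for turn $n+1$. We let $h_0$ be the rule which picks $o$. The \emph{translator} is Player I.
\end{enumerate}
Let $R$ be one of these game trees. A position $s\in R$ determines a position $x^s\in T$, and a rule $h^s_m$ for each turn $m\leq|s|$ of the translator. We use the same notation for infinite plays. Let $U$ be the tree over $R$ consisting of all pairs $(s,t)$ such that $t\in\tilde T$, $\pi(t)=x^s$, and
\[t(m)=h^s_m(t\res m)\quad\text{for every turn $m<|t|$ of the translator.}\]
The translator wins a play $z$ of $R$ if $z\in p[U]$.
\end{definition}

\begin{lemma}\label{LemmaTranslate}
If the translator has a winning strategy in every translation game, then there is $\varphi$ such that $(\tilde T,\pi,\varphi)$ is a covering of $T$.
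\end{lemma}
\begin{proof}
Fix such winning strategies, and fix a default legal move at every position of $\tilde T$. Let $\tilde\sigma$ be a strategy for a player $J$ in $\tilde T$. For each turn $m$ of $J$, let $h_m$ be the rule which follows $\tilde\sigma$ at positions in $\tilde\sigma$ and makes the default move elsewhere. This rule depends only on $\tilde\sigma\res(m+1)$.

Let $R=R_{II}$ if $J$ is Player II. Otherwise, let $R=R_o$, where $o$ is the first move of $\tilde\sigma$. Define $\varphi(\tilde\sigma)$ to be the strategy in $T$ which follows the fixed winning strategy in $R$, pretending that the opponent names the rules $h_m$.

The move of $\varphi(\tilde\sigma)$ at turn $m$ uses only the rules for turns up to $m$, so (C2) holds. Every $x\in[\varphi(\tilde\sigma)]$, together with the rules $h_m$, forms a play $z\in p[U]$. A witness to this is a play $\tilde x$ of $\tilde T$ with $\pi(\tilde x)=x$ in which $J$ obeys every $h_m$. By induction, all initial segments of $\tilde x$ lie in $\tilde\sigma$. This proves (C3).
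\end{proof}

Fix a translation game $R$, with its tree $U$. We show that the translator wins it by working in an ultrapower, where larger forcing notions are legal moves.

Let $\lambda=2^{2^\kappa}$. Let $\mathcal{W}$ be a normal fine measure on $\mathcal{P}_\kappa(\lambda)$, and let $j:V\to M$ be the ultrapower embedding. Then $j$ has critical point $\kappa$, we have $\lambda<j(\kappa)$, and $M$ is closed under $\lambda$-sequences. In particular, $M$ contains $R$, all plays of $R$, and the tree
\[U^*=\big\{(s,t):s\in R\text{ and }t\in j(U_s)\big\}.\]
Since $j$ fixes $T$ and its positions, $(s,t)\in U^*$ holds exactly when $t\in j(\tilde T)$, $j(\pi)(t)=x^s$, and
\begin{equation}\label{eqRules}
t(m)=j(h^s_m)(t\res m)\quad\text{for every turn $m<|t|$ of the translator.}
\end{equation}
Here $j(\tilde T)$ is the game defined in $M$ just as $\tilde T$ was defined in $V$, but with moves of rank less than $j(\kappa)$.

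In $V$, we have
\begin{equation}\label{eqDown}
p[U^*]\subset p[U].
\end{equation}
Indeed, if $z\in p[U^*]$, then $j(z)=\langle j(z(n)):n\in\N\rangle$ belongs to $p[j(U)]$. This is absolute to $M$, so $z\in p[U]$ by elementarity.

As $j(\kappa)$ is a limit of Woodin cardinals in $M$, we may fix a Woodin cardinal $\delta$ of $M$ with $\lambda<\delta<j(\kappa)$. Our aim is to verify the hypothesis of Lemma \ref{LemmaPullback} in $M$, for the tree $U^*$. We start with the games in which Player I translates.

\begin{lemma}\label{LemmaOne}
Suppose $R=R_o$, where $o=(\PP,\dot\sigma,y)$. Let $\dot\tau$ be a $\PP$-name for the strategy for Player I in $R$ which follows $\dot\sigma$ and ignores the rules. Then, in $M$, the poset $\PP\times\coll(\omega,\delta)$ forces $[\dot\tau]\subset p[U^*]$.
\end{lemma}
\begin{proof}
Put $\QQ=\coll(\omega,\delta)$. Let $G$ be $(\PP\times\QQ)$-generic over $M$, and let $z\in M[G]$ be a play in $[\dot\tau^G]$. Then $x^z\in[\dot\sigma^G]$. Choose a name $\dot x\in M$ for $x^z$, of rank less than $j(\kappa)$, which is forced by every condition to lie in $[\dot\sigma]$.

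We construct a play of $j(\tilde T)$ which satisfies \eqref{eqRules}, in which Player II answers with $\QQ$ and $\dot x$, and in which all conditions belong to $G$. Its first move is $j(o)=o$.

Suppose we have reached a position $t$ of odd length $n$. Let $r\in G$ be its last condition, or the greatest element of $\PP\times\QQ$ if $n=1$. Each $(n+1)$-decisive $r'\leq r$ gives a legal move for Player II; when $n=1$, this move is $(\QQ,\dot x,r')$. The rule $j(h^z_{n+1})$ replies to that move with a condition $r''\leq r'$.

The set of all these replies $r''$ is dense below $r$. It belongs to $M$, since it is defined from $t$, $\QQ$, $\dot x$, and the single rule $j(h^z_{n+1})\in M$. So some reply $r''$ is in $G$, and then so is the corresponding $r'$. Extend $t$ by these two moves.

All conditions in the resulting play lie in $G$, so its projection is $\dot x^G=x^z$. Hence it witnesses $z\in p[U^*]$.
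\end{proof}

For Player II there is no name given in advance. We obtain one from determinacy.

\begin{lemma}\label{LemmaWH}
Let $g$ be $\coll(\omega,\lambda)$-generic over $M$. Then, in $M[g]$, the tree $R$ is countable and $U^*$ is $j(\kappa)$-weakly homogeneous.
\end{lemma}
\begin{proof}
Note that $g$ is also generic over $V$. Since $R$ has size at most $\lambda$ in $M$, it is countable in $M[g]$.

Let $\mathcal{M}$ be the set of all $\kappa$-complete ultrafilters on the sets $(V_\kappa)^n$, for $n\in\N$. It has size at most $\lambda$, so $j\res\mathcal{M}\in M$, and $j[\mathcal{M}]$ is countable in $M[g]$. Each element of $j[\mathcal{M}]$ is $j(\kappa)$-complete in $M$, and therefore generates a $j(\kappa)$-complete ultrafilter in $M[g]$. We show that these ultrafilters witness the lemma.

Suppose $z,w\in M[g]$ and $w$ witnesses $z\in p[U^*]$. Each $w\res n$ belongs to $M$, so we can define
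\begin{equation}\label{eqDerived}
\mu_n=\big\{B\subset(V_\kappa)^n: w\res n\in j(B)\big\}\in\mathcal{M}.
\end{equation}
Each $\mu_{n+1}$ projects to $\mu_n$, and $U_{z\res n}\in\mu_n$. Hence the ultrafilters generated by the $j(\mu_n)$ form a tower, and
\[U^*_{z\res n}=j(U_{z\res n})\in j(\mu_n).\]
This tower belongs to $M[g]$, because $j\res\mathcal{M}$ and the restriction of $j$ to the subsets of $V_\kappa$ belong to $M$.

It remains to check that the tower is countably complete in $M[g]$. Let $\langle B_n:n\in\N\rangle\in M[g]$ be a sequence of sets of measure one. After shrinking them, we may assume that $B_n\in j(\mu_n)$. We need a branch through the tree
\[K=\big\{t: t\res n\in B_n\text{ for all }n\leq|t|\big\}.\]
Let $e:M\to M'$ be the ultrapower embedding computed in $M$ from $j(\mathcal{W})$. For each $n$, equation \eqref{eqDerived} is a statement in $V$ about $\mu_n$, $w\res n$, and the ultrapower by $\mathcal{W}$. Applying $j$ to it, we find that $j(\mu_n)$ is the ultrafilter derived from $e$ and $j(w\res n)$. Thus
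\[j(w\res n)\in e(B_n)\quad\text{for all }n.\]
The critical point of $e$ is $j(\kappa)>\lambda$, so $e$ extends to an elementary embedding of $M[g]$ into $M'[g]$. The sequences $j(w\res n)$ extend one another, so in $V[g]$ they form an infinite branch through $e(K)$. By absoluteness, $e(K)$ has an infinite branch in $M'[g]$. By elementarity, $K$ has one in $M[g]$.
\end{proof}

\begin{lemma}\label{LemmaTwo}
Suppose $R=R_{II}$. Then, in $M$, there is a $\coll(\omega,\lambda)$-name $\dot\tau$ for a strategy for Player II in $R$ such that $\coll(\omega,\lambda)\times\coll(\omega,\delta)$ forces $[\dot\tau]\subset p[U^*]$.
\end{lemma}
\begin{proof}
We first show that no condition of $\coll(\omega,\lambda)$ forces over $M$ that Player I has a strategy in $R$ whose plays all avoid $p[U^*]$.

Suppose some condition forces that $\dot\Sigma$ is such a strategy. We may assume that it also decides the first move of $\dot\Sigma$, say as $(y,h_1)$. Let $\PP$ be the part of $\coll(\omega,\lambda)$ below this condition. Forgetting the rules named by $\dot\Sigma$ leaves a strategy for Player I in $T$. Let $\dot\sigma$ be a $\PP$-name for it of rank less than $j(\kappa)$. Then
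\[o=(\PP,\dot\sigma,y)\]
is a legal first move in $j(\tilde T)$. Let $(\QQ,\dot x,r_1)$ be the reply to $o$ prescribed by $j(h_1)$. Since $\dot x$ is forced to lie in $[\dot\sigma]$, there is a $(\PP\times\QQ)$-name $\dot z\in M$ for the unique play in $[\dot\Sigma]$ whose moves in $T$ are given by $\dot x$.

Pass to a generic extension of $V$ in which the dense open subsets of $\PP\times\QQ$ lying in $M$ can be listed as $D_2,D_4,\hdots$. There we continue the play of $j(\tilde T)$. Suppose $n\geq2$ is even and $r_{n-1}$ has been played. Let Player I choose an $(n+1)$-decisive condition $r_n\leq r_{n-1}$ which lies in $D_n$ and decides the rule for turn $n+1$ named in $\dot z$. Call that rule $h_{n+1}$, and let Player II choose $r_{n+1}$ according to $j(h_{n+1})$.

The conditions $r_n$ generate a filter $G\times H$ which is $(\PP\times\QQ)$-generic over $M$. Put $\Sigma=\dot\Sigma^G$ and $z=\dot z^{G\times H}$. Then $z\in[\Sigma]$, and the rules named in $z$ are $h_1,h_3,\hdots$. The play we constructed satisfies \eqref{eqRules} and projects to $x^z$, so it witnesses $z\in p[U^*]$. But $[\Sigma]\cap p[U^*]=\varnothing$ holds in $M[G]$, and this statement is absolute. This contradiction proves the claim.

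Now let $g$ be $\coll(\omega,\lambda)$-generic over $M$. In $M[g]$, the cardinal $\delta<j(\kappa)$ is still Woodin. By Lemma \ref{LemmaWH} and Theorem \ref{TheoremWH}(2), the game on $R$ in which Player II wins the plays in $p[U^*]$ is determined there. By the claim, Player II has a winning strategy $\tau\in M[g]$.

Let $U'\in M[g]$ be the tree given by Theorem \ref{TheoremWH}(1) for $U^*$. Then $[\tau]\cap p[U']=\varnothing$ in $M[g]$, and hence in every extension of $M[g]$. In an extension of $M[g]$ by $\coll(\omega,\delta)$, the projections of $U^*$ and $U'$ are still complementary, so $[\tau]\subset p[U^*]$ there. Since $g$ was arbitrary, there is a name $\dot\tau$ as required.
\end{proof}

We can now prove Theorem \ref{covering}. Let $R$ be any translation game. By Lemma \ref{LemmaOne} or Lemma \ref{LemmaTwo}, the hypothesis of Lemma \ref{LemmaPullback} holds in $M$ for $R$, $U^*$, and the translator. So the translator has a strategy $\tau\in M$ all of whose plays in $M$ belong to $p[U^*]$. Every play of $R$ is in $M$, so $[\tau]\subset p[U]$ by \eqref{eqDown}. By Lemmata \ref{LemmaClopen} and \ref{LemmaTranslate}, there is a covering of $T$ which unravels every $A_m$. This is the case $k=0$.

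For general $k$, consider each position $s\in T$ of length $2k$. The sets $\{x:s^\frown x\in A_m\}$ are ${<}\kappa$-universally Baire in the tree $\{t:s^\frown t\in T\}$, so some covering $(\tilde T_s,\pi_s,\varphi_s)$ of that tree unravels them all. Form $\tilde T$ by attaching $\tilde T_s$ to $T\res2k$ at each $s$. Let $\pi$ and $\varphi$ act as the identity on the first $2k$ turns, and as $\pi_s$ and $\varphi_s$ after $s$. This is a $k$-covering which unravels every $A_m$, and Theorem \ref{covering} is proved.

\begin{remark}
The proof only uses that $\kappa$ is $2^{2^\kappa}$-supercompact. The pair $(\tilde T,\pi)$ does not depend on the embedding $j$, which is needed only to find $\varphi$.
\end{remark}

\section{Proof of Lemma \ref{LemmaPullback}}\label{SectPullback}
Player $J$ will follow $\dot\tau$, interpreting it by a filter which is built during the game. This filter can only be generic over a countable set. We first show that almost every countable set will do.

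Fix a limit ordinal $\alpha<\delta$ such that $R,\PP\in V_\alpha$. Call a countable set $X\subset V_\alpha$ \emph{bad} if there are a play $z\in[R]$ and a descending sequence $(q_n)_{n\in\N}$ in $\PP$ such that:
\begin{enumerate}
\item every $q_n$ and every $z\res n$ belongs to $X$;
\item every dense open subset of $\PP$ which belongs to $X$ contains some $q_n$;
\item for every $n$, some $q_m$ forces $z\res n\in\dot\tau$;
\item $z\notin p[U]$.
\end{enumerate}

\begin{lemma}\label{LemmaBad}
The set $a$ of bad sets is not stationary.
\end{lemma}
\begin{proof}
Suppose it is. By Theorem \ref{TheoremTower}, in a generic extension $V[G]$ by a poset of size $\delta$ there is an elementary embedding $i:V\to N$, with $N$ transitive and $i[V_\alpha]\in i(a)$. Let $z'$ and $(q'_n)_{n\in\N}$ witness this in $N$.

By (1), there are a play $z$ of $R$ and a descending sequence $(q_n)_{n\in\N}$ in $\PP$, both in $V[G]$, such that $z'\res n=i(z\res n)$ and $q'_n=i(q_n)$ for all $n$. If $D\in V$ is a dense open subset of $\PP$, then $i(D)\in i[V_\alpha]$, so $D$ contains some $q_n$ by (2). Hence the $q_n$ generate a filter $g$ which is $\PP$-generic over $V$. By (3) and elementarity, $z\in[\dot\tau^g]$.

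The model $V[G]$ is a generic extension of $V[g]$ by a poset of size at most $\delta$. It is therefore contained in some extension $V[g][h]$ by $\coll(\omega,\delta)$. By the hypothesis of Lemma \ref{LemmaPullback}, $z\in p[U]$ holds in $V[g][h]$, and so in $V[G]$.

Let $w\in V[G]$ witness this. Then $(z'\res n,i(w\res n))\in i(U)$ for all $n$, so $z'\in p[i(U)]$ in $V[G]$. By absoluteness this holds in $N$, contrary to (4).
\end{proof}

By Lemma \ref{LemmaBad}, there is a function $f:(V_\alpha)^{<\omega}\to V_\alpha$ such that no countable set closed under $f$ is bad. We describe a strategy for $J$.

During the game, $J$ maintains an increasing sequence of countable subsets of $V_\alpha$ closed under $f$, and a descending sequence of conditions in $\PP$. The latest condition always forces that the current position belongs to $\dot\tau$. At each of her turns, she does the following.
\begin{enumerate}
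\item She extends the latest condition to one which decides the move of $\dot\tau$ at the current position, and which lies in the next dense open set on a list described below. Then she makes that move.
\item She enlarges her countable set to one which is closed under $f$ and contains the new condition and all posit so far.
\item She schedules, for later turns, all dense open subsets of $\PP$ in the enlarged set.
\end{enumerate}
The list is kept by a standard bookkeeping, so that each scheduled set is reached at some turn. When no set is due, she uses $\PP$ itself. Moves by the opponent keep the position inside $\dot\tau$, since $\dot\tau$ is forced to be a strategy for $J$. All choices are made using a fixed wellordering, so this defines a strategy $\tau$.

Let $z\in[\tau]$, let $(q_n)_{n\in\N}$ be the conditions chosen along $z$, and let $X$ be the union of the countable sets. Then $X$ is countable and closed under $f$, so it is not bad. Yet $z$ and $(q_n)_{n\in\N}$ satisfy clauses (1)--(3) in the definition of a bad set. Hence clause (4) fails, that is, $z\in p[U]$. This proves Lemma \ref{LemmaPullback}.

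\section{Universally Baire sets}\label{SectUB}
We finish by relating unravelling to the Baire property. The converse direction of Theorem \ref{main} needs no large cardinals beyond the inaccessibility of $\kappa$.

\begin{lemma}\label{LemmaConverse}
Let $\kappa$ be inaccessible and $A\subset\N^\N$. Suppose that $F^{-1}[A]$ can be unravelled whenever $T\in V_\kappa$ is a game tree and $F:[T]\to\N^\N$ is continuous. Then $A$ is ${<}\kappa$-universally Baire.
\end{lemma}
\begin{proof}
Let $\gamma<\kappa$ be an infinite cardinal. By Feng--Magidor--Woodin \cite[Theorem 2.1]{FMW92}, the required pair of trees for $\coll(\omega,\gamma)$ exists provided that $F^{-1}[A]$ has the Baire property for every continuous $F:\gamma^\N\to\N^\N$. Fix such an $F$ and put $B=F^{-1}[A]$.

For $s\in\gamma^{<\N}$, consider the Banach--Mazur game in which the players alternately choose proper extensions, starting from $s$, and Player I wins if the resulting sequence lies in $B$. Its tree belongs to $V_\kappa$, and its payoff is a continuous preimage of $A$. So the payoff can be unravelled, and the game is determined.

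By the Banach--Mazur theorem \cite[Section 8.H]{Ke95}, either $B$ is meager in the neighborhood given by $s$, or it is comeager in some smaller neighborhood. Let $O$ be the union of the basic open sets in which $B$ is comeager, and $O'$ the union of those in which it is meager. Then $O\cup O'$ is dense and open. By the Banach category theorem, $B$ is comeager in $O$ and meager in $O'$. Thus $B$ differs from $O$ by a meager set.
\end{proof}

\begin{lemma}[Woodin]\label{LemmaLR}
If $\kappa$ is supercompact, then every set of reals in $L(\mathbb{R})$ is ${<}\kappa$-universally Baire.
\end{lemma}
\begin{proof}
Woodin showed that if $\eta$ is a limit of Woodin cardinals and there is a measurable cardinal above $\eta$, then for every $\gamma<\eta$, each set of reals in $L(\mathbb{R})$ is the projection of a $\gamma$-weakly homogeneous tree (see \cite{Wo88} and \cite[Section 3.3]{La04}). There are such $\eta$ cofinally in $\kappa$. Now apply Theorem \ref{TheoremWH}(1).
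\end{proof}

In Theorem \ref{main}, the implication from (1) to (2) follows from Proposition \ref{PropPreimage} and Theorem \ref{covering}, and the converse is Lemma \ref{LemmaConverse}. Corollary \ref{maincor} follows from Lemma \ref{LemmaLR} and Theorem \ref{covering}, applied to $T=\N^{<\N}$.

\end{document}
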